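\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}
\title{Crossing numbers of highly twisted knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A full twist on $\eta$ strands of a knot diagram adds $\eta(\eta-1)$ crossings. Baker and Motegi conjectured that, when $\eta$ is the wrapping number of the knot about the twisting circle, the crossing number itself grows at this rate. They proved this when the strands all run in the same direction. In this paper, we prove the conjecture for every twist family of knots. The proof uses a new lower bound on crossing number, which comes from the colored HOMFLY polynomial of the reverse parallel of a knot. We also give an application to satellite knots.
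\end{abstract}

\maketitle

\section{Introduction}

The crossing number of a knot is easy to bound from above, since any diagram will do. Sharp lower bounds are scarce. They are known for special classes, such as alternating, adequate and torus knots, in which the entire diagram has a prescribed form.

It is natural to ask what happens when only part of a diagram has a prescribed form. Suppose that many full twists are added to some strands of an arbitrary knot. Baker and Motegi \cite{BM} conjectured that, unless the number of twisted strands can be reduced, almost all the new crossings are needed. The main result of this paper is a proof of their conjecture. We begin with the definitions needed to state it.

\subsection{Definitions}

Let $K$ be a knot in $S^3$, and let $U$ be an unknot disjoint from $K$. Then $K$ lies in the solid torus $Y$ that is the exterior of $U$. The \emph{wrapping number} $\eta$ is the least number of points in which a meridian disk of $Y$ meets $K$ transversely. The \emph{winding number} $\omega$ is the absolute value of the algebraic intersection number of $K$ with such a disk.

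\begin{define}
For $n\in\Z$, let $K_n\subset S^3$ be the image of $K$ under $n$ full right-handed twists of $Y$ along a meridian disk. The knots $K_n$ form a \emph{twist family}. The family is \emph{coherent} if $\omega=\eta$.
\end{define}

We write $c(K)$ for the crossing number. A full twist on $\eta$ strands can be drawn with $\eta(\eta-1)$ crossings, so
\begin{equation}\label{eqn:upper}
c(K_n)\leq \eta(\eta-1)|n|+O(1).
\end{equation}

\subsection{Twist families}

The following is the Stable Crossing Number Conjecture of \cite{BM}.

\begin{theorem}\label{thm:main}
For every twist family of knots with wrapping number $\eta$,
\[ \lim_{|n|\to\infty}\frac{c(K_n)}{|n|}=\eta(\eta-1). \]
\end{theorem}

Baker and Motegi proved this for coherent families, and for families with $\eta=2$ that satisfy a non-cancellation condition. In general, they bounded the lower limit from below by $\omega x$, where $x\leq\eta-1$ is the Thurston norm of the class of the punctured meridian disk. That bound comes from the Seifert genus, and it gives nothing when $\omega=0$. In that case they left even linear growth as a conjecture. They also conjectured, more precisely, that $c(K_{n+1})-c(K_n)=\eta(\eta-1)$ for all large $n$. We do not prove this refinement.

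In Section~\ref{sec:satellites}, we deduce from Theorem~\ref{thm:main} that the strongest form of the Satellite Crossing Number Conjecture stated in \cite{BM} holds when a satellite and its companion are sufficiently twisted together.

\subsection{Polynomial invariants}

Theorem~\ref{thm:main} follows from two results on quantum invariants. We normalize the HOMFLY polynomial $P$ of framed oriented links by
\[ P(L_+)-P(L_-)=(q^{-1}-q)P(L_0), \qquad P(\emptyset)=1. \]
A positive curl multiplies $P$ by $a^{-1}$, and a disjoint circle multiplies it by $(a-a^{-1})/(q-q^{-1})$. To define $P_N(L)\in\Q(q)[a^{\pm1}]$, replace each component of $L$ by $N$ parallel copies, and insert the Hecke idempotent on which every positive crossing acts as $-q$. See \cite{AM}.

The \emph{reverse parallel} $K^\pm$ of a framed knot $K$ consists of two oppositely oriented copies of $K$, parallel along the framing, each with the induced framing.

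\begin{define}
Let $\deg$ denote the degree of a rational function of $q$, so that $\deg q=1$. For $N\geq1$, define
\[ \deg_N\Big(\sum_j c_j(q)a^j\Big)=\max_j\,\big(\deg c_j+(N-1)j\big). \]
This is additive under products, and so it extends to $\Q(q,a)$.
\end{define}

\begin{theorem}\label{thm:degree}
Suppose $K$ has a diagram with $c\geq1$ crossings, and give $K$ the blackboard framing. Then for all $N\geq1$,
\[ \deg_N P_N(K^\pm)\leq 2N(N+1)\,c+(N-1)^2. \]
\end{theorem}

The closest earlier results are Morton's inequalities \cite{Morton} and van der Veen's colored versions of them \cite{vdV}, which bound the degrees in $a$ and in $q$ separately. Reverse parallels have been used to study braid index, for example in \cite{DM}. The point of Theorem~\ref{thm:degree} is the weight $N-1$ given to $a$. With this weight, the main summand of $P_N(K^\pm)$ has a degree that does not depend on framing. Thus we need no information about the writhe of a minimal diagram.

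The second result prevents cancellation. Fix a framing of $K\subset Y$, and cut $Y$ along a meridian disk that meets $K$ in $\eta$ points. Color the resulting tangle by the irreducible $U_q(\sltwo)$--module $V_N$ of highest weight $N$. This gives an endomorphism of a tensor product of $\eta$ modules, each equal to $V_N$ or its dual \cite{RT}. It acts on the line of weight $\eta N$ by a scalar $\tau_N$, which we call the \emph{top coefficient}.

\begin{theorem}\label{thm:top}
If $\eta\geq1$, then $\tau_N\neq0$ for infinitely many even $N$.
\end{theorem}

Ren showed that $\tau_1$ can vanish, which disproved the wrapping number conjecture of Hoste and Przytycki \cite{Ren}. He asked whether higher colors detect the wrapping number, and recorded that this would imply that the colored Jones polynomials detect the unknot. For us Theorem~\ref{thm:top} is a tool. We know of no published proof, so we give one in Sections~\ref{sec:sums} and~\ref{sec:surfaces}.

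\section{Degrees from twisting}\label{sec:twisting}

In this section, we prove Theorem~\ref{thm:main} assuming Theorems~\ref{thm:degree} and~\ref{thm:top}. We use the following standard facts \cite{AM, RT}.
\begin{enumerate}
\item At $a=q^M$, $P_N$ is the invariant of $U_v(\gl_M)$ with $v=q^{-1}$, where each component is colored by the exterior power $\Lambda^N$.
\item At $a=q^{-2}$, $P_N$ is the invariant of $U_v(\gl_2)$ with $v=-q$, where each component is colored by the symmetric power $S^N$.
\item Parallel strands correspond to tensor products. A full twist on a bundle of framed strands acts on an irreducible $U_v(\gl_M)$--summand of highest weight $(\lambda_1,\lambda_2,\dots,-\mu_2,-\mu_1)$ by the scalar
\[ v^{M(|\lambda|+|\mu|)+2\cont(\lambda)+2\cont(\mu)}. \]
\end{enumerate}
Here $\lambda$ and $\mu$ are partitions, and $\cont(\lambda)$ is the sum, over the boxes of $\lambda$, of the column index minus the row index. If $|\lambda|=k$, then $-2\cont(\lambda)\leq k(k-1)$, with equality only for a single column.

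Let $K[r]$ denote the framed knot $K$ with $r$ positive curls added. Put $\theta_j=a^{-2j}q^{2j(j-1)}$, and define
\[ G_N(K)=\sum_{r=0}^N\beta_r\,P_N(K[r]^\pm), \qquad\text{where}\qquad \sum_{r=0}^N\beta_rt^r=\prod_{j=0}^{N-1}(t-\theta_j). \]

\begin{lemma}\label{lemma:crossing-bound}
For any knot $K$ with any framing,
\[ \deg_N G_N(K)\leq 2N(N+1)\big(c(K)+N+1\big)+(N-1)^2. \]
\end{lemma}

\begin{proof}
For $M\geq2N$, the module $\Lambda^N\otimes(\Lambda^N)^*$ is the sum, over $0\leq j\leq N$, of the irreducible modules for which $\lambda$ and $\mu$ are columns of height $j$. A curl acts on the $j$th summand by $\theta_j$. Hence only the summand with $j=N$ contributes to $G_N$, and $G_N(K[1])=\theta_NG_N(K)$ at $a=q^M$. This holds for all large $M$, so it holds identically.

Now $\deg_N\theta_j=2j(j-N)$. Taking $j=N$, we see that $\deg_NG_N(K)$ is independent of the framing. Taking $j<N$, we see that $\deg_N\beta_r\leq0$. So we may apply Theorem~\ref{thm:degree} to a minimal diagram of $K$ with between $1$ and $N+1$ curls added.
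\end{proof}

Fix a framing of $K\subset Y$, and give $K_n$ the image of this framing under the twisting.

\begin{lemma}\label{lemma:growth}
Suppose that $\eta\geq2$, $N\geq1$ and $\tau_{2N}\neq0$. Then, as $n\to+\infty$,
\[ \deg_NG_N(K_n)=2N^2\eta(\eta-1)\,n+O(1). \]
\end{lemma}

\begin{proof}
At $a=q^M$, the value $G_N(K_n)$ is the quantum trace of a fixed endomorphism of $(\Lambda^N\otimes(\Lambda^N)^*)^{\otimes\eta}$, composed with $n$ full twists. For large $M$, the eigenvalues of the full twist are values of monomials in the finite set
\[ \mathcal{E}=\{\,a^{-2k}q^{-2\cont(\lambda)-2\cont(\mu)} : |\lambda|=|\mu|=k\leq\eta N\,\}. \]
So the sequence $G_N(K_n)$ satisfies the linear recurrence with characteristic polynomial $\prod_{\theta\in\mathcal{E}}(t-\theta)$. Again this is true for all large $M$, hence identically in $a$. Thus
\[ G_N(K_n)=\sum_{\theta\in\mathcal{E}}c_\theta\,\theta^n, \qquad c_\theta\in\Q(q,a). \]
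A monomial with $|\lambda|=|\mu|=k$ has $\deg_N$ at most $2k(k-N)$, with equality only for two columns. Since $\eta\geq2$, the monomial $\theta_{\eta N}$ is the unique element of $\mathcal{E}$ of largest degree. Its degree is $2N^2\eta(\eta-1)$. It remains to show that its coefficient is non-zero.

Suppose not. Then $G_N(K_n)$ satisfies the recurrence with the factor $t-\theta_{\eta N}$ omitted. This recurrence has Laurent polynomial coefficients, so we may set $a=q^{-2}$. A monomial with $|\lambda|=|\mu|=k$ then becomes a power of $q$ with exponent at most $2k(k+1)$, again with equality only for two columns. So $q^{2\eta N(\eta N+1)}$ is not a root of the specialized recurrence.

On the other hand, for $\gl_2$ we have $S^N\otimes(S^N)^*=V_0\oplus V_2\oplus\dots\oplus V_{2N}$, with the center acting trivially. A curl acts on $V_{2j}$ by $q^{2j(j+1)}$, which is the value of $\theta_j$. Hence at $a=q^{-2}$, $G_N(K_n)$ is a fixed non-zero multiple of the $U_v(\sltwo)$--invariant of $K_n$ colored by $V_{2N}$. That invariant is
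\[ \sum_{k=0}^{\eta N}t_k\,\frac{v^{2k+1}-v^{-2k-1}}{v-v^{-1}}\,q^{2k(k+1)n}, \]
where $t_k$ is the trace of the tangle on the highest weight vectors of weight $2k$. We have $t_{\eta N}=\tau_{2N}(v)\neq0$. So every linear recurrence for this sequence has $q^{2\eta N(\eta N+1)}$ as a root. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eqn:upper}, we may assume that $\eta\geq2$, and we need only a lower bound. Theorem~\ref{thm:top} gives arbitrarily large $N$ with $\tau_{2N}\neq0$. For each of these, Lemmas~\ref{lemma:crossing-bound} and~\ref{lemma:growth} give
\[ \liminf_{n\to+\infty}\frac{c(K_n)}{n}\geq\frac{N}{N+1}\,\eta(\eta-1). \]
Now let $N\to\infty$. For negative $n$, apply the same argument to the mirror image of $K\cup U$.
\end{proof}

\section{Diagrams of reverse parallels}\label{sec:parallels}

Our goal in this section is to prove Theorem~\ref{thm:degree}. We use a state sum in which closed curves gain degree by turning counterclockwise. We will see that, in a reverse parallel, these curves lose at least as much degree at positive crossings.

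\subsection{The state sum}

We recall the formula of Murakami, Ohtsuki and Yamada \cite{MOY} for $P_N$ at $a=q^M$. Take an oriented link diagram, and view each crossing with both strands pointing upwards. A \emph{state} labels each edge by a set of $N$ \emph{colors} from $\{1,\dots,M\}$. At a crossing, let $A,B$ be the incoming labels and $A',B'$ the outgoing labels, listed from left to right. We require that $A+B=A'+B'$ as multisets.

Let $\inv(A,B)$ be the number of pairs $(i,j)\in A\times B$ with $i<j$. For $A\cap B\subset C\subset A$, put
\[ \langle C;A,B\rangle=q^{(N^2-|C|^2)/2-\inv(C,A\smallsetminus C)-\inv(A\smallsetminus C,B)}. \]
A crossing of sign $\pm$ has weight
\[ w_\pm(A,B;A',B')=\sum_{A\cap B\subset C\subset A\cap A'}(-1)^{N-|C|}q^{\mp|C|}\langle C;A,B\rangle\langle C;A',B'\rangle. \]
This is the expansion of a crossing into ladders from \cite{MOY}, with $C$ labeling the thin side of the ladder. Let $W$ be the product of the crossing weights of the state.

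The edges carrying color $i$ form disjoint simple closed curves, once we take the oriented smoothing of each crossing where all four edges carry $i$. Let $r_i$ be the number of these curves that run counterclockwise, minus the number that run clockwise. The formula is
\begin{equation}\label{eqn:moy}
P_N\big|_{a=q^M}=\sum_{\text{states}}W\,q^{\sum_i(M+1-2i)r_i}.
\end{equation}

\begin{lemma}\label{lemma:weights}
Put $\nu(A)=\sum_{i\in A}\max(N+1-i,0)$. Then
\[ \deg w_+(A,B;A',B')\leq N^2-\nu(A)-\nu(A'), \qquad \deg w_-(A,B;A',B')\leq N. \]
\end{lemma}

\begin{proof}
The term of $w_+$ indexed by $C$ has degree $N^2-y-y'$, where
\[ y=\tfrac12|C|(|C|+1)+\inv(C,A\smallsetminus C)+\inv(A\smallsetminus C,B), \]
and $y'$ is the same expression in $A'$ and $B'$. We may rewrite this as
\[ y=\sum_{i\in C}\#\{j\in A:j\geq i\}+\sum_{i\in A\smallsetminus C}\#\{j\in B:j\geq i\}, \]
since $A\smallsetminus C$ is disjoint from $B$. A set of $N$ positive integers has at least $N+1-i$ elements that are at least $i$. So $y\geq\nu(A)$, and likewise $y'\geq\nu(A')$.

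The matrix $w_-$ is symmetric. It represents the inverse braiding on $\Lambda^N\otimes\Lambda^N$, and its eigenvalues are $(-1)^jq^{N-j(j+1)}$ for $0\leq j\leq N$. (Explicitly, for fixed $A+B$, it is the matrix of $\sum_k(-1)^kq^{N-k}F^{(k)}E^{(k)}$ on the zero weight space of a tensor power of $V_1$, and this eigenvalue occurs on the summands $V_{2j}$. See \cite{CKM}.) For real $q>1$, the entries of this real symmetric matrix are bounded by its spectral radius, which is at most $q^N$. So they have degree at most $N$.
\end{proof}

\subsection{Generic rank}

The degree $\deg_N$ cannot be computed by setting $a=q^{N-1}$, since $P_N$ vanishes there. Instead we recover the coefficients of $P_N$ from large values of $M$. As in \cite{vdV}, we do this by grouping states according to the relative order of their colors. However, we keep the first $N-1$ colors fixed.

\begin{lemma}\label{lemma:generic}
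Suppose the diagram has total rotation number zero. Then $\deg_NP_N$ is at most the maximum, over all $M\geq N$ and all states, of
\begin{equation}\label{eqn:state-degree}
\deg W+\sum_{i=1}^{N-1}(2N-1-2i)\,r_i.
\end{equation}
\end{lemma}

\begin{proof}
Write $M=N-1+M'$. Call a state \emph{packed} if the colors greater than $N-1$ that it uses are $N,\dots,N-1+l$, for some $l\geq0$. There are finitely many packed states. Every state is obtained from a unique packed state by moving these $l$ colors, preserving their order, to positions $N-1+i_j$ with $1\leq i_1<\dots<i_l\leq M'$. This does not change $W$.

The sum $\sum_ir_i$ is $N$ times the rotation number of the diagram, so it is zero. We may therefore add $N-1$ to each coefficient $M+1-2i$ in \eqref{eqn:moy}. The total contribution of the states obtained from a packed state is then
\[ W\,q^{\sum_{i<N}(M'+2N-1-2i)r_i}\,S(M'), \qquad S(M')=\sum_{i_1<\dots<i_l}q^{\sum_j(M'+1-2i_j)r'_j}, \]
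where $r'_j=r_{N-1+j}$ is computed in the packed state.

For $0\leq j\leq l$, put $\sigma_j=(r'_1+\dots+r'_j)-(r'_{j+1}+\dots+r'_l)$. Note that $\sigma_0=-\sigma_l$. The number $M'+1-2i$ counts the positions after $i$, minus the positions before $i$. So in the exponent of $S(M')$, position $i_j$ contributes $(\sigma_{j-1}+\sigma_j)/2$, and an unused position with exactly $j$ used positions before it contributes $\sigma_j$. Hence $S(M')$ is $q^{\sigma_0+\dots+\sigma_l}$ times the complete symmetric polynomial of degree $M'-l$ in $q^{\sigma_0},\dots,q^{\sigma_l}$. That is, $S(M')$ is the sum of the finite residues of
\[ x^{M'}\prod_{j=0}^l\frac{q^{\sigma_j}}{x-q^{\sigma_j}}. \]
The residue at a pole $x=q^\sigma$ has the form $q^{\sigma M'}p_\sigma(M')$, where $p_\sigma$ is a polynomial over $\Q(q)$. Substituting $x=q^\sigma u$ gives
\[ p_\sigma(0)=q^\sigma\operatorname*{Res}_{u=1}\prod_{j=0}^l\frac{1}{q^{\sigma-\sigma_j}u-1}. \]
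Expand the $j$th factor in powers of $u-1$. Every coefficient has degree at most $-\max(\sigma-\sigma_j,0)$. Therefore $\deg p_\sigma(0)\leq\min_j\sigma_j\leq0$.

Now write $P_N=\sum_jc_ja^j$. Then \eqref{eqn:moy} equals $\sum_jc_jq^{(N-1)j}q^{jM'}$ for all $M'\geq1$. The sequences $(M')^hq^{jM'}$ are linearly independent over $\Q(q^{1/2})$. Comparing the terms with $h=0$, we find that $c_jq^{(N-1)j}$ is a finite sum of terms
\[ W\,q^{\sum_{i<N}(2N-1-2i)r_i}\,p_\sigma(0). \]
Each of these has degree at most \eqref{eqn:state-degree}.
\end{proof}

\subsection{Squares and faces}

Let $D$ be a knot diagram with $c\geq1$ crossings. Let $D^\pm$ be its blackboard reverse parallel, oriented so that each strand has the adjacent face of $D$ on its right. This diagram has rotation number zero.

Each crossing of $D$ becomes four crossings of $D^\pm$, at the corners of a small square. We call the sides of these squares \emph{square edges}. In local coordinates, the four strands run east along $y=-1$, north along $x=1$, west along $y=1$, and south along $x=-1$. From this we read off two facts. First, the signs of the crossings alternate around the square, so each square edge has exactly one end at a positive crossing. Second, at each crossing the two square edges are the left-hand edges, with labels $A$ and $A'$.

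\begin{lemma}\label{lemma:rotation}
In any state of $D^\pm$, let $n_i$ be the number of square edges carrying color $i$. Then $r_i\leq1+n_i/2$.
\end{lemma}

\begin{proof}
Shade the faces of $D$ in checkerboard fashion. Each crossing of $D^\pm$ lies at a corner of one face of $D$; give it the shade of that face. The ends of a square edge have opposite shades, and the ends of any other edge have the same shade. So each closed curve of color $i$ contains an even number of square edges.

If a curve contains no square edges, then it runs around a face of $D$, keeping that face on its right. Thus it is clockwise, unless the face is the unbounded one. So, with at most one exception, each counterclockwise curve of color $i$ contains at least two square edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The diagram $D^\pm$ has $2c$ crossings of each sign. By Lemma~\ref{lemma:weights} and the two facts above, every state satisfies
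\[ \deg W\leq2cN^2+2cN-\sum_{i=1}^{N-1}(N+1-i)\,n_i. \]
By Lemma~\ref{lemma:rotation},
\[ \sum_{i=1}^{N-1}(2N-1-2i)\,r_i\leq(N-1)^2+\sum_{i=1}^{N-1}\big(N-\tfrac12-i\big)\,n_i. \]
Add these inequalities and apply Lemma~\ref{lemma:generic}.
\end{proof}

\section{Sums and weights}\label{sec:sums}

It remains to prove Theorem~\ref{thm:top}. In this section, we show that a $q$--hypergeometric sum has non-zero values far out in a given direction, unless a certain piecewise linear system has a solution. In the next section, we turn such a solution into a surface.

The argument combines several known ideas. We look for recurrences whose coefficients are free of the summation variables, as do Wilf and Zeilberger \cite{WZ}. We study a module over a quantum torus by means of weights, following Bieri and Strebel \cite{BS} and Brookes and Groves \cite{BG}. Lemma~\ref{lemma:gluing} is a form of Tate's argument for Laurent coverings \cite{Tate}.

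\subsection{Solutions}

We work over the field $\bigcup_n\Q(q^{1/n})$. Put $\{n\}=q^n-q^{-n}$ and $\{n\}!=\{1\}\cdots\{n\}$. Define
\[ g(n)=1/\{n\}!, \qquad h(n)=\{n\}! \qquad (n\geq0), \]
and set $g(n)=h(n)=0$ for $n<0$. Fix the following data.
\begin{itemize}
\item A finite set $I$, and a function $\Phi(d)=\prod_{\alpha\in I}\Phi_\alpha(d_\alpha)$ on $\Z^I$, where each $\Phi_\alpha$ is $g$ or $h$.
\item A rational subspace $\cL_\R\subset\R^I$, with lattice $\cL=\cL_\R\cap\Z^I$.
\item A linear surjection $\pi\colon\cL_\R\to\R^2$ taking $\cL$ into $\Z^2$, such that each fiber contains only finitely many points of $\cL$ where $\Phi\neq0$.
\item A function $\Theta(d)=\epsilon(d)q^{B(d,d)/2+L(d)}$ on $\cL$. Here $\epsilon\colon\cL\to\{\pm1\}$ is a homomorphism, $B$ is a rational symmetric bilinear form, and $L$ is a rational linear form.
\end{itemize}
For $u\in\Z^2$, put
\[ Z(u)=\sum_{d\in\cL,\ \pi(d)=u}\Theta(d)\Phi(d). \]

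To each of $g$ and $h$ we assign a list of vectors $(\rho,s)\in\Z^2$, together with numbers $\gamma$, as follows.
\begin{equation}\label{eqn:table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc|cccc}
 & \multicolumn{3}{c|}{g} & \multicolumn{4}{c}{h}\\ \hline
(\rho,s) & (-1,0)&(1,1)&(1,-1) & (-1,0)&(1,0)&(-1,1)&(-1,-1)\\
\gamma & 0&-\frac12&-\frac12 & 0&-1&\frac12&\frac12
\end{array}
\end{equation}

\begin{define}\label{def:solution}
A point $\psi=(\rho,s)\in\R^I\times\R^I$ is a \emph{solution} if the following hold.
\begin{enumerate}
\item[(S1)] We have $s\in\ker\pi$, and there is a linear form $\xi$ on $\R^2$ such that $B(s,d)+\rho\cdot d=\xi(\pi(d))$ for all $d\in\cL_\R$. We call $\xi$ the \emph{boundary} of $\psi$.
\item[(S2)] Each $\psi_\alpha=(\rho_\alpha,s_\alpha)$ equals $n_\alpha e_\alpha$, where $n_\alpha\geq0$ and $e_\alpha$ is one of the vectors listed for $\Phi_\alpha$.
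\end{enumerate}
Put $\gamma(\psi)=\sum_\alpha n_\alpha\gamma(e_\alpha)$. A \emph{subsolution} of $\psi$ is a solution $\psi'=(\rho',s')$, with any boundary, such that each $\psi'_\alpha$ is a non-negative multiple of $\psi_\alpha$. We say that $\psi$ is \emph{good} if $\gamma(\psi')\geq L(s')$ for every rational subsolution $\psi'$.
\end{define}

Note that subsolutions of good solutions are good.

\begin{prop}\label{prop:sums}
Suppose that $Z(0)\neq0$. Let $\Xi$ be a non-empty rational polyhedron of linear forms on $\R^2$, possibly unbounded. Suppose that no good rational solution has its boundary in $\Xi$. Then for every $J$ there exists $u$ such that $Z(u)\neq0$ and $\xi(u)\geq J$ for all $\xi\in\Xi$.
\end{prop}

\subsection{Filtrations}

Let $X_\alpha$ and $T_\alpha$ be the operators on functions on $\Z^I$ that multiply by $q^{d_\alpha}$, and that replace $d_\alpha$ by $d_\alpha+1$, respectively. The \emph{monomials} $m=X^\ell T^\beta$, for $\ell,\beta\in\Z^I$, are linearly independent, and they commute up to powers of $q$. A point $\psi=(\rho,s)$ gives each monomial a \emph{weight}
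\[ \psi(X^\ell T^\beta)=\ell\cdot s+\beta\cdot\rho. \]
For $Q\subset\R^I\times\R^I$ and $J\in\Z$, let $\cA(Q,J)$ be the span of the monomials that have weight at least $J$ at every point of $Q$. Put $\cM(Q,J)=\cA(Q,J)\Phi$.

We will use the following fact twice. Adjoin some central variables to the $X_\alpha$ and $T_\alpha$, and consider the algebra spanned by the monomials whose exponents lie in a rational polyhedral cone. By Gordan's lemma, it is generated by finitely many elements that commute up to non-zero scalars. So it is a quotient of an iterated skew polynomial ring, and hence it is noetherian.

\begin{lemma}\label{lemma:gluing}
Suppose a compact rational polytope $Q$ is cut into closed cells $Q_1,\dots,Q_r$ by finitely many rational hyperplanes. Then there is a constant $C$ such that $\bigcap_j\cM(Q_j,J)\subset\cM(Q,J-C)$ for all $J$.
\end{lemma}

\begin{proof}
By induction, it suffices to treat one hyperplane, cutting $Q$ into $Q_+$ and $Q_-$ with non-empty intersection $Q_0$. A linear function that is less than $J$ somewhere on $Q_+$ and somewhere on $Q_-$ is less than $J$ somewhere on $Q_0$. Hence
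\[ \cA(Q_0,J)=\cA(Q_+,J)+\cA(Q_-,J). \]
Also $\cA(Q,J)=\cA(Q_+,J)\cap\cA(Q_-,J)$.

The graded algebra $\bigoplus_J\cA(Q_0,J)t^J$ is noetherian. So there are finitely many $r_j\in\cA(Q_0,J_j)$ annihilating $\Phi$, such that every element of $\cA(Q_0,J)$ annihilating $\Phi$ has the form $\sum_jb_jr_j$ with $b_j\in\cA(Q_0,J-J_j)$. Since $Q$ is compact, we may choose $C\geq0$ so that $r_j\in\cA(Q,J_j-C)$ for all $j$.

Now suppose that $y_+\Phi=y_-\Phi$ with $y_\pm\in\cA(Q_\pm,J)$. Write $y_+-y_-=\sum_j(b_j^+-b_j^-)r_j$ with $b_j^\pm\in\cA(Q_\pm,J-J_j)$. Then
\[ y=y_+-\sum_jb_j^+r_j=y_--\sum_jb_j^-r_j \]
lies in both $\cA(Q_+,J-C)$ and $\cA(Q_-,J-C)$, and $y\Phi=y_+\Phi$.
\end{proof}

Let $\|\psi\|$ denote the supremum norm.

\begin{lemma}\label{lemma:truncation}
Let $R$ be a non-empty rational polyhedron. For an integer $W$, put $R_W=\{\psi\in R:\|\psi\|\leq W\}$. If $W$ is sufficiently large, then for all $J$,
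\[ \cM(R,0)\cap\cM(R_W,J)\subset\cM(R,J-W). \]
\end{lemma}

\begin{proof}
For $n\geq0$, let $\cM_{J,n}$ be the span of the functions $m\Phi$, where $m$ is a monomial with $\psi(m)+n\|\psi\|\geq J$ for all $\psi\in R$. Thus $\cM_{J,0}=\cM(R,J)$. The condition on $(m,J,n)$ defines a rational polyhedral cone. So $\cM_*=\bigoplus\cM_{J,n}t^Jy^n$ is a cyclic module over a noetherian algebra, which contains the central elements $t^{-1}$ and $y$. The elements of $\cM_*/y\cM_*$ killed by some power of $t^{-1}$ form a finitely generated submodule, and so a single power $t^{-C}$ kills them all. This means that
\begin{equation}\label{eqn:torsion}
\cM_{J,n}\cap\bigcup_{J'}\cM_{J',n-1}\subset\cM_{J-C,n-1} \qquad (n\geq1).
\end{equation}

Take $W\geq C$ such that $R_W$ is non-empty. Suppose that $\psi(m)\geq J$ on $R_W$. By linear programming duality, there is a real number $\nu\geq0$ such that $\psi(m)+\nu(\|\psi\|-W)\geq J$ on $R$. With $n=\lceil\nu\rceil$, we get $m\Phi\in\cM_{J+(n-1)W,n}$.

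So any $\phi\in\cM(R,0)\cap\cM(R_W,J)$ is a sum $\phi_0+\dots+\phi_n$ with $\phi_j\in\cM_{J+(j-1)W,j}$. If $n\geq1$, then $\phi_n=\phi-\phi_0-\dots-\phi_{n-1}$ lies in $\cM_{J',n-1}$ for some $J'$. By \eqref{eqn:torsion}, it lies in $\cM_{J+(n-2)W,n-1}$, and we may absorb it into $\phi_{n-1}$. Repeating this, we reach $n=0$.
\end{proof}

\subsection{Recurrences}

For an integral point $\psi=(\rho,s)$, define $z_\psi=q^{-\rho\cdot s/2}X^\rho T^{-s}$. Direct calculation gives
\begin{equation}\label{eqn:commute}
z_\psi^n=z_{n\psi}, \qquad z_\psi\,m=q^{-\psi(m)}\,m\,z_\psi.
\end{equation}
Assume now the hypotheses of Proposition~\ref{prop:sums}. Let $R$ be the set of points satisfying (S1) with boundary in $\Xi$. This is a rational polyhedron, and it is non-empty since we may take $s=0$. If $\psi$ and $\psi'$ both satisfy (S1), with $\psi'$ integral, then
\begin{equation}\label{eqn:weight-zero}
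\psi(z_{\psi'})=\rho'\cdot s-s'\cdot\rho=-B(s',s)+B(s,s')=0.
\end{equation}

\begin{lemma}\label{lemma:local}
For each $\psi\in R$, there are a neighborhood $O$ of $\psi$ in $R$ and a point $\psi'=(\rho',s')$ with even integer coordinates satisfying \textup{(S1)}, such that the following holds. For every $J$ there is a polynomial $p$ with
\[ p(q^{L(s')})\neq0 \qquad\text{and}\qquad p(z_{\psi'})\Phi\in\cM(O,J). \]
\end{lemma}

\begin{proof}
On all of $\Z$, the functions $g$ and $h$ are annihilated by
\[ X-X^{-1}-T^{-1} \qquad\text{and}\qquad (X-X^{-1})-(X-X^{-1})^2T^{-1}, \]
respectively. In each case, the least weight of a monomial in the operator is attained more than once exactly when $(\rho,s)$ is a non-negative multiple of a vector listed in \eqref{eqn:table}.

\smallskip
\underline{Case 1: $\psi$ is not a solution.} Then for some $\alpha$, the operator annihilating $\Phi_\alpha$ has a unique monomial of least weight. Multiplying on the left by its inverse, we express $\Phi$ as a combination of functions $m\Phi$ with $\psi(m)>0$. These finitely many weights are bounded below by a positive constant on a neighborhood $O$. Iterating, $\Phi\in\cM(O,J)$ for all $J$. Take $\psi'=0$ and $p=1$.

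\smallskip
\underline{Case 2: $\psi$ is a solution.} The subsolutions of $\psi$ with boundary in $\Xi$ form a non-empty rational polyhedron, which contains a rational point. That point is not good. So $\psi$ has a rational subsolution $\psi'$ with
\begin{equation}\label{eqn:violation}
\gamma(\psi')<L(s').
\end{equation}
After scaling, $\psi'_\alpha=n_\alpha e_\alpha$ with $n_\alpha$ a non-negative even integer. Here $e_\alpha$ is the listed vector in the direction of $\psi_\alpha$, and we ignore the indices with $\psi_\alpha=0$.

Consider the terms of least weight in the operator annihilating $\Phi_\alpha$. Up to left multiplication by a monomial and a scalar, they form a polynomial in $z=z_{e_\alpha}$. The seven cases are as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
 & e_\alpha & \text{terms of least weight} & \text{polynomial}\\ \hline
g & (-1,0) & X-X^{-1} & z^2-1\\
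g & (1,1) & -X^{-1}-T^{-1} & z+q^{-1/2}\\
g & (1,-1) & X-T^{-1} & z-q^{-1/2}\\
h & (-1,0) & X-X^{-1} & z^2-1\\
h & (1,0) & -(X-X^{-1})^2T^{-1} & (z^2-q^{-2})^2\\
h & (-1,1) & -X^{-1}-X^{-2}T^{-1} & z+q^{1/2}\\
h & (-1,-1) & X-X^2T^{-1} & z-q^{1/2}
\end{array}
\]
Each polynomial divides $y_\alpha^2$, where $y_\alpha=z_{e_\alpha}^2-q^{2\gamma(e_\alpha)}$. Hence $y_\alpha^2\Phi$ is a combination of functions $m\Phi$, where $m$ is a monomial in $X_\alpha$ and $T_\alpha$ with $e_\alpha(m)>0$.

From now on write $z=z_{\psi'}=\prod_\alpha z_{e_\alpha}^{n_\alpha}$, and $\gamma'=\gamma(\psi')$. The $z_{e_\alpha}$ commute, and they have weight zero for both $\psi$ and $\psi'$. In the ring they generate, $z-q^{\gamma'}$ lies in the ideal generated by the $y_\alpha$. So with $E=|I|+1$, the power $(z-q^{\gamma'})^E$ lies in the ideal generated by the $y_\alpha^2$. Therefore
\[ (z-q^{\gamma'})^E\Phi\in\operatorname{span}(\cG\Phi), \]
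where $\cG$ is a finite set of monomials $m$ with $\psi(m)>0$ and $\psi'(m)\geq0$. By \eqref{eqn:commute}, for any monomial $m$,
\[ (z-q^{\gamma'-\psi'(m)})^E\,m\Phi\in\operatorname{span}(m\cG\Phi). \]

Let $\cG^n$ be the set of products of $n$ elements of $\cG$, and put
\[ p_n(z)=\prod_{j=0}^{n-1}\prod_{m\in\cG^j}(z-q^{\gamma'-\psi'(m)})^E. \]
By induction on $n$, $p_n(z)\Phi$ is a combination of functions $z^jm\Phi$ with $m\in\cG^n$. Choose $O$ so that the weights of the elements of $\cG$ are bounded below on $O$ by a positive constant. By \eqref{eqn:weight-zero}, $z$ has weight zero on $O$. So $p_n(z)\Phi\in\cM(O,J)$ for large $n$. Finally, every root of $p_n$ is a power of $q$ with exponent at most $\gamma'$. By \eqref{eqn:violation}, $q^{L(s')}$ is not a root.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sums}]
For a function $\phi$ whose restriction to $\cL\cap\ker\pi$ has finite support, put
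\[ \ev(\phi)=\sum_{d\in\cL\cap\ker\pi}\Theta(d)\phi(d). \]
We need two properties of this functional. First, let $\psi'$ have even coordinates and satisfy (S1). Replacing $d$ by $d+s'$ in the sum gives
\begin{equation}\label{eqn:eigen}
\ev(z_{\psi'}\phi)=q^{L(s')}\ev(\phi),
\end{equation}
because $B(s',\cdot)+\rho'$ vanishes on $d+s'/2\in\ker\pi$.

Second, suppose that $m=X^\ell T^\beta$ has weight bounded below on $R$. The polyhedron $R$ is invariant under translation by the vector space of points satisfying (S1) with boundary zero. So the weight of $m$ vanishes on this space. Taking $s=0$ and $\rho\perp\cL_\R$, we find that $\beta\in\cL$. Taking any $s\in\ker\pi$, we then find that $\ell\cdot s=B(\beta,s)$. It follows that
\begin{equation}\label{eqn:shift}
\ev(m\Phi)=\Theta(\beta)^{-1}Z(\pi(\beta)) \qquad\text{and}\qquad \psi(m)=\xi(\pi(\beta)),
\end{equation}
for any $\psi\in R$ with boundary $\xi$.

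Now fix $W$ as in Lemma~\ref{lemma:truncation}. Cover the compact polytope $R_W$ by finitely many neighborhoods from Lemma~\ref{lemma:local}. Cut $R_W$ by rational hyperplanes into cells, each contained in one of these neighborhoods. Let $C$ be the constant of Lemma~\ref{lemma:gluing}. None of these choices depends on $J$.

Given $J$, apply Lemma~\ref{lemma:local} to each neighborhood, with $J+C+W$ in place of $J$. Let $\Pi$ be the product of the resulting operators $p(z_{\psi'})$. By \eqref{eqn:commute} and \eqref{eqn:weight-zero}, the factors commute, and they preserve $\cM(Q,J')$ for every $Q\subset R$ and every $J'$. Hence $\Pi\Phi$ lies in $\cM(R,0)$, and in $\cM(Q,J+C+W)$ for every cell $Q$. By Lemmas~\ref{lemma:gluing} and~\ref{lemma:truncation}, $\Pi\Phi\in\cM(R,J)$.

By \eqref{eqn:eigen}, $\ev(\Pi\Phi)$ is a non-zero multiple of $Z(0)$. So $\ev(m\Phi)\neq0$ for some monomial $m=X^\ell T^\beta$ in $\cA(R,J)$. Every $\xi\in\Xi$ is the boundary of a point of $R$. Thus \eqref{eqn:shift} shows that $u=\pi(\beta)$ has the required properties.
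\end{proof}

\section{Surfaces from sums}\label{sec:surfaces}

In this section, we prove Theorem~\ref{thm:top}. We write the $\sltwo$ state sum in the form considered above, and we show that a good solution gives a meridian disk. The correspondence between quantum factorials and tetrahedra is familiar from the quantization of gluing equations \cite{Dimofte}. Euler characteristics of surfaces appear as exponents of $q$ in \cite{FKB}, and in the strong slope conjecture \cite{KT}.

\subsection{Flows on a diagram}

Write $Y=\mathbb{A}\times[0,1]$, where $\mathbb{A}$ is a round annulus in the plane. Take an oriented diagram of $K$ in $\mathbb{A}$ with at least one crossing, such that the chosen meridian disk lies over a radial arc. We call this arc the \emph{cut}. It meets the diagram in $\eta$ points. We use the blackboard framing, since framing only changes $\tau_N$ by a unit.

As $\eta\geq1$, the inner face $f_0$ and the outer face $f_\infty$ are distinct annuli, and all other faces are disks. If a face $f$ has $n_f$ corners, put $e(f)=1-n_f/4$.

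Mark a \emph{switch point} $p$ off the cut on each edge that joins an overcrossing to an undercrossing. Put $\sigma_p=1$ if the edge runs from over to under, and $\sigma_p=-1$ otherwise. The switch points divide $K$ into \emph{over-arcs} and \emph{under-arcs}.

A \emph{flow} $\lambda$ assigns a real number to each edge, so that at each crossing $x$ the value increases by some amount $2d_x$ along the over-strand, and decreases by $2d_x$ along the under-strand. Let $\lambda_x^+$ and $\lambda_x^-$ be the averages of the two values on the over-strand and on the under-strand. Let $\lambda_p$ be the value at $p$, and let $\epsilon_x$ be the sign of $x$.

A flow is equivalent to a \emph{height function} $H$ on faces with $H(f_\infty)=0$: the value on an edge is the height on its left minus the height on its right. The net counterclockwise flow through the cut is $i=H(f_0)$.

Let $I$ consist of an index $x$ for each crossing, two indices $p$ and $p'$ for each switch point, and one further index $0$. A real number $N$ and a flow $\lambda$ determine $d\in\R^I$, with coordinates $d_x$ as above and
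\[ d_p=\tfrac12(N-\sigma_p\lambda_p), \qquad d_{p'}=\tfrac12(N+\sigma_p\lambda_p), \qquad d_0=\tfrac12N. \]
The map $(N,\lambda)\mapsto d$ is injective. Let $\cL_\R$ be its image, and let $\pi(d)=(N,i)$. The only role of $d_0$ is to make $N$ even on $\cL$. Take $\Phi_{p'}=h$, and $\Phi_\alpha=g$ for all other indices. Finally, put
\[ \epsilon(d)=\prod_x\epsilon_x^{d_x}, \qquad B(d,d)=\sum_x\epsilon_x\lambda_x^+\lambda_x^-, \qquad L(d)=-\sum_fe(f)H(f). \]
If $\Phi(d)\neq0$, then $\lambda$ is monotone on each over-arc and under-arc, and $|\lambda_p|\leq N$. So all values of $\lambda$ lie in $\{-N,-N+2,\dots,N\}$. Thus the sums $Z(N,i)$ are finite, $Z(0,0)=1$, and $Z(N,i)=0$ unless $N$ is even and $|i|\leq\eta N$.

\begin{lemma}\label{lemma:state-sum}
For even $N\geq0$, $Z(N,\eta N)$ is a non-zero multiple of $\tau_N$.
\end{lemma}

\begin{proof}
Put $[n]=\{n\}/\{1\}$. The module $V_N$ has a basis $v_0,\dots,v_N$, where $v_n$ has weight $2n-N$, with $Ev_n=[N-n]v_{n+1}$ and $Fv_n=[n]v_{n-1}$. The $R$--matrix is
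\[ q^{\mathsf{h}\otimes\mathsf{h}/2}\sum_{n\geq0}q^{n(n-1)/2}\frac{\{1\}^n}{[n]!}\,E^n\otimes F^n, \]
where $\mathsf{h}$ acts by the weight \cite{Kassel}. Draw every crossing with both strands pointing upwards and vertically tangent. Then the invariant of $K$ is a sum over labelings of edges by weights $\lambda_e$. Each term is a product of entries of $R^{\pm1}$, multiplied by $q^{-\sum_e\lambda_e\rot(e)}$, where $\rot(e)$ is the counterclockwise rotation number of the edge. The terms with total weight $\eta N$ through the cut sum to a power of $q$ times $\tau_N$.

For both signs of crossing, $E$ acts on the over-strand and $F$ on the under-strand. So the labelings that contribute are flows with all $d_x\geq0$. The entry at $x$ is the matrix entry of $E^{d_x}\otimes F^{d_x}$, multiplied by
\[ \epsilon_x^{d_x}\,\frac{\{1\}^{d_x}}{[d_x]!}\;q^{\epsilon_x(\lambda_x^+\lambda_x^--d_x)/2}\;q^{d_x(\lambda_x^--\lambda_x^+)/2}. \]
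The last exponent is one eighth of the difference between the sums of squares of the incoming and outgoing weights. These exponents therefore sum to zero.

The entries of the powers of $E$ and $F$ telescope along each over-arc and under-arc, leaving $\prod_p[d_{p'}]!/[d_p]!$. Since $\sum_p(d_{p'}-d_p)=\sum_p\sigma_p\lambda_p=2\sum_xd_x$, the powers of $\{1\}$ cancel when we convert $[n]!$ to $\{n\}!$. So the factorials combine to give $\{N/2\}!\,\Phi(d)$.

It remains to compute the rotation term. At a crossing, let $H_l,H_r,H_t,H_b$ be the heights at the left, right, top and bottom corners. The top and bottom corners are cusps, and the other two are smooth. Apply the turning tangent theorem to each bounded region of the plane. This gives
\begin{align*}
\sum_e\lambda_e\rot(e)&=\sum_fH(f)-\tfrac12\sum_x(H_t+H_b)\\
&=\sum_fe(f)H(f)+\tfrac14\sum_x(H_l+H_r-H_t-H_b).
\end{align*}
Now $H_l+H_r-H_t-H_b=-2\epsilon_xd_x$. So the terms in $\epsilon_xd_x$ cancel from the total exponent, which is $B(d,d)/2+L(d)$.
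\end{proof}

\subsection{The linear equations}

Let $s\in\ker\pi$ have height function $H$, so that $H(f_0)=H(f_\infty)=0$. Write $\bar H_x$ for the average of $H$ over the four corners at $x$. Write $\bar H_p$ and $\bar H_e$ for its averages over the two sides of a switch point or an edge.

\begin{lemma}\label{lemma:bilinear}
For $d\in\cL_\R$ with flow $\lambda$, we have $B(s,d)=2\sum_xd_x\bar H_x-\sum_p\sigma_p\lambda_p\bar H_p$.
\end{lemma}

\begin{proof}
Let $\mu$ be the flow of $s$. At a crossing $x$, the quantity $\bar H_e$ changes by $-\epsilon_x\mu_x^-$ along the over-strand, and by $\epsilon_x\mu_x^+$ along the under-strand. So the product $\lambda_e\bar H_e$ changes by
\[ 2d_x\bar H_x-\epsilon_x\lambda_x^+\mu_x^- \qquad\text{and}\qquad -2d_x\bar H_x+\epsilon_x\lambda_x^-\mu_x^+, \]
respectively. Its total change along the over-arcs is $\sum_p\sigma_p\lambda_p\bar H_p$, and its total change along the under-arcs is the negative of this. Hence $\sum_x\epsilon_x\lambda_x^+\mu_x^-$ and $\sum_x\epsilon_x\lambda_x^-\mu_x^+$ both equal the stated expression. Their average is $B(s,d)$.
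\end{proof}

\begin{lemma}\label{lemma:potential}
Let $s\in\ker\pi$ and $\rho\in\R^I$, with $\rho_0=0$. Put
\[ u_x=\bar H_x+\tfrac12\rho_x, \qquad u_p=\bar H_p+\tfrac12(\rho_p-\rho_{p'}). \]
Then $(\rho,s)$ satisfies \textup{(S1)} with boundary $ki-\kappa N$ if and only if $\kappa=-\frac12\sum_p(\rho_p+\rho_{p'})$ and there is a function $\varphi$ on $K$ with the following properties.
\begin{enumerate}
\item It jumps by $-\sigma_pu_p$ at each switch point, by $-k$ where $K$ crosses the cut counterclockwise, and by $k$ where $K$ crosses the cut clockwise. Elsewhere it is locally constant.
\item At each crossing $x$, its value on the over-strand minus its value on the under-strand is $u_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:bilinear},
\[ B(s,d)+\rho\cdot d=\tfrac12N\sum_p(\rho_p+\rho_{p'})+2\sum_xd_xu_x-\sum_p\sigma_p\lambda_pu_p. \]
So (S1) with this boundary amounts to the formula for $\kappa$, together with
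\begin{equation}\label{eqn:flow}
2\sum_xd_xu_x-\sum_p\sigma_p\lambda_pu_p=ki \qquad\text{for all flows }\lambda.
\end{equation}
If $\varphi$ exists, then \eqref{eqn:flow} says that the jumps of $\varphi\lambda$ around $K$ sum to zero, and so it holds.

Conversely, assume \eqref{eqn:flow}. Applying it to the constant flow $1$ shows that the jumps in (1) sum to zero. So some $\varphi$ satisfies (1). Now apply it to the flow that is $1$ on the arc of $K$ from the over-strand at $x$ to the under-strand at $x$, and $0$ elsewhere. This gives (2).
\end{proof}

\subsection{Building a surface}

Condition (S2) has the following meaning here. At a crossing, either $s_x=0$ and $\rho_x\leq0$, or $\rho_x=|s_x|>0$. At a switch point we have $s_{p'}=-s_p$. Either $s_p=0$ and $\rho_p\leq0$, with $\rho_{p'}$ arbitrary, or $\rho_p=-\rho_{p'}=|s_p|>0$. Finally, $s_0=0$ and $\rho_0\leq0$. From \eqref{eqn:table},
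\begin{equation}\label{eqn:gamma}
\gamma(\psi)-L(s)=\sum_fe(f)H(f)-\tfrac12\sum_x|s_x|-\sum_p\max(\rho_{p'},0).
\end{equation}
Call a solution \emph{reduced} if $\rho_0=0$, and there is no switch point at which $\rho_p$ and $\rho_{p'}$ are both negative.

\begin{lemma}\label{lemma:surface}
Let $\psi$ be a reduced rational solution with boundary $ki-\kappa N$, where $k>0$. After multiplying $\psi$ by a positive integer, there is a surface $S$ properly embedded in $Y$ and transverse to $K$, with a sign at each point of $S\cap K$, such that the following hold.
\begin{enumerate}
\item The boundary of $S$ consists of $k$ meridians of $Y$, and the signs sum to $\kappa$.
\item Let $S'$ be a component of $S$, with $k'$ boundary curves and $n'$ negative points. Then $\psi$ has a rational subsolution $\psi'=(\rho',s')$ with
\[ \gamma(\psi')-L(s')=\chi(S')-k'-2n'. \]
\end{enumerate}
\end{lemma}

The signs are only labels; they do not come from an orientation of $S$.

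\begin{proof}
Take a rational function $\varphi$ as in Lemma~\ref{lemma:potential}, and scale so that $k$ and all values of $\varphi$, $H$ and $\rho$ are even integers. Let $C$ be a large integer. Put $w=H+2C$ on faces, $t=C+\varphi$ on over-arcs, and $b=C-\varphi$ on under-arcs. Then
\begin{equation}\label{eqn:matching}
t+b=\bar w_x+\tfrac12\rho_x \ \text{ at } x, \qquad t+b=\bar w_p+\tfrac12(\rho_p-\rho_{p'}) \ \text{ at } p.
\end{equation}
On crossing the cut counterclockwise, $t$ decreases by $k$ and $b$ increases by $k$.

\smallskip
\underline{Step 1: Faces and edges.} Over each face $f$, away from the cut, place $w(f)$ horizontal sheets. Along an over-arc, erect a vertical fin above the projection surface, with $K$ running along its top, and place $2t$ sheets parallel to the fin. Suppose the faces beside an edge have $\bar w+\delta$ and $\bar w-\delta$ sheets, with $\delta\geq0$. Join the top $t+\delta$ sheets of the first face and the top $t-\delta$ sheets of the second to the fin sheets. Join the remaining $\bar w-t$ sheets straight across. At the top of the fin, join its sheets in $t$ nested pairs, with $K$ inside the innermost pair. Along an under-arc, do the same with a fin below the projection surface, and with $b$ in place of $t$. All these numbers of sheets are positive, since $C$ is large.

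After straightening, a cross-section over an edge consists of $\bar w$ arcs. For an over-arc, reading from the top, there are $t-\delta$ arcs running across, then $\delta$ nested arcs that turn back around $K$, then further arcs running across. If $\delta=0$, then $K$ lies just below the top $t$ arcs. For an under-arc the same holds with $b$, reading from the bottom.

\smallskip
\underline{Step 2: Crossings.} At a crossing, the four faces and the two fins meet like the six sheets at a vertex of a special spine. They are dual to the edges of a tetrahedron, and Step~1 gives normal arcs on its faces. (See \cite{Matveev}.) The three sums of weights on opposite edges are
\[ 2\bar w_x+s_x, \qquad 2\bar w_x-s_x, \qquad 2t+2b=2\bar w_x+\rho_x. \]
By (S2), the largest sum occurs at least twice. This is the condition for the normal arcs to bound disjoint normal triangles and quadrilaterals. We fill in $S$ with these disks, and with $t+b$ bands joining the fin sheets in nested pairs. If $s_x=0$, there are $-\rho_x/2$ quadrilaterals, and each meets the four faces. Otherwise there are $|s_x|$ quadrilaterals, and each meets both fins and two opposite faces.

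\smallskip
\underline{Step 3: Switch points.} At $p$ we have $\delta=|s_p|$. If $s_p\neq0$, then \eqref{eqn:matching} gives $t+b=\bar w_p+\delta$. So the straightened cross-sections on the two sides of $p$ agree, including the position of $K$, and we join them by a product.

If $s_p=0$, both cross-sections consist of $\bar w_p$ parallel arcs, which we join by a product. The knot moves vertically from one level to the other, meeting $|t+b-\bar w_p|$ sheets. Since $\psi$ is reduced, this number is $|\rho_p|/2+|\rho_{p'}|/2$. Declare $|\rho_p|/2$ of these points to have type $p$, and the rest to have type $p'$. A point is negative if it has type $p'$ and $\rho_{p'}>0$. All other points are positive. The signs sum to $-\frac12\sum_p(\rho_p+\rho_{p'})=\kappa$.

\smallskip
\underline{Step 4: The cut.} Compare the radial cross-sections just before and just after the cut, moving counterclockwise. The first consists of a certain pattern with $k$ horizontal arcs above it. The second consists of the same pattern, with $K$ in the same position, and $k$ horizontal arcs below it. Glue the two copies of the pattern. Extend the $k$ upper arcs to $\mathbb{A}\times\{1\}$, and the $k$ lower arcs to $\mathbb{A}\times\{0\}$. This completes $S$.

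On each component of $\partial\mathbb{A}\times[0,1]$, the boundary of $S$ consists of $k$ spirals running from bottom to top. Since $w(f_0)=w(f_\infty)$, the inner and outer spirals correspond under radial projection. So each boundary curve consists of two corresponding spirals and two radial arcs. It crosses the top annulus once and bounds a disk in $Y$. Thus it is a meridian, which proves (1).

\smallskip
\underline{Step 5: Components.} Let $S'$ be a component of $S$. Define $w'$, $t'$ and $b'$ by counting only the sheets of $S'$. At the cut, $k'$ of its sheets leave through the top and $k'$ enter through the bottom. So $w'$ is well defined on faces, while $t'$ and $b'$ change by $-k'$ and $k'$. By the description of the boundary curves, $w'(f_0)=w'(f_\infty)$. Hence $H'=w'-w'(f_\infty)$ is the height function of some $s'\in\ker\pi$.

Put $\rho'_x=2(t'+b'-\bar w'_x)$ and $\rho'_0=0$. If $s_p\neq0$, put $\rho'_p=-\rho'_{p'}=|s'_p|$. If $s_p=0$, let $|\rho'_p|$ and $|\rho'_{p'}|$ be twice the numbers of points of $S'\cap K$ of types $p$ and $p'$, and give them the signs of $\rho_p$ and $\rho_{p'}$. Then \eqref{eqn:matching} holds for the primed quantities. So $\psi'$ satisfies (S1), by Lemma~\ref{lemma:potential}.

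Each non-zero $\psi_\alpha$ records a number of quadrilaterals, of arcs turning back, or of intersection points. The pair $\psi'_\alpha$ is $\psi_\alpha$ multiplied by the fraction of these that belong to $S'$, and it is zero if $\psi_\alpha$ is zero. Thus $\psi'$ is a subsolution.

\smallskip
\underline{Step 6: Euler characteristic.} Consider the part of $S'$ over a small disk around $x$. Each normal triangle meets two faces and one fin. If $s_x=0$, there are $2t'+2b'$ triangles and $\bar w'_x-t'-b'$ quadrilaterals. If $s_x\neq0$, every normal disk meets two faces, so there are $2\bar w'_x$ disks, and $t'+b'=\bar w'_x+|s'_x|/2$. In both cases we attach $t'+b'$ bands, and the result has Euler characteristic $\bar w'_x-|s'_x|/2$.

A cross-section over an edge $e$ has $\bar w'_e$ arcs. At the cut, we leave $k'$ pairs of arcs unglued, which raises the count by $k'$. Therefore
\begin{align*}
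\chi(S')&=k'+\sum_fw'(f)\chi(f)-\sum_e\bar w'_e+\sum_x\big(\bar w'_x-\tfrac12|s'_x|\big)\\
&=k'+\sum_fw'(f)\big(\chi(f)-\tfrac14n_f\big)-\tfrac12\sum_x|s'_x|.
\end{align*}
Since $\sum_f(\chi(f)-n_f/4)=\chi(\mathbb{A})=0$, we may replace $w'$ by $H'$. This vanishes on the two annular faces, so the sum over faces is $\sum_fe(f)H'(f)$. Finally, $\sum_p\max(\rho'_{p'},0)=2n'$. Comparing with \eqref{eqn:gamma} proves (2).
\end{proof}

\begin{prop}\label{prop:good}
If a good rational solution has boundary $ki-\kappa N$ with $k>0$, then $\kappa\geq k\eta$.
\end{prop}

\begin{proof}
Replace $\rho_0$ by $0$. Wherever $\rho_p$ and $\rho_{p'}$ are both negative, increase them by the same amount until one is zero. Since $2d_0=d_p+d_{p'}=N$, the result is a subsolution with the same $k$ and no larger $\kappa$. So we may assume that the solution is reduced. Scale it, and let $S$ be the surface of Lemma~\ref{lemma:surface}. Because the solution is good, every component $S'$ satisfies
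\[ \chi(S')\geq k'+2n'. \]

Suppose that $k'\geq1$. Since $\chi(S')\leq2-k'$, the component is a disk with no negative points. Its boundary is a meridian, so it meets $K$ in at least $\eta$ points. There are exactly $k$ such components.

Suppose that $k'=0$. Then $n'\leq1$. A closed surface in $Y$ meets $K$ in an even number of points, so the signs on $S'$ have non-negative sum.

Adding over all components gives $\kappa\geq k\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Let $\Xi$ be the ray of linear forms $k(i-\eta N)+N$, for $k\geq1$. These have $\kappa=k\eta-1$. By Proposition~\ref{prop:good}, no good rational solution has its boundary in $\Xi$. So for any $J>0$, Proposition~\ref{prop:sums} gives $(N,i)$ such that $Z(N,i)\neq0$ and
\[ k(i-\eta N)+N\geq J \qquad\text{for all }k\geq1. \]
Letting $k\to\infty$ shows that $i\geq\eta N$. But $Z(N,i)\neq0$ implies that $N$ is even and $i\leq\eta N$. Hence $i=\eta N$ and $N\geq J$. By Lemma~\ref{lemma:state-sum}, $\tau_N\neq0$.
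\end{proof}

Both results assumed in Section~\ref{sec:twisting} are now proved, and so is Theorem~\ref{thm:main}.

\section{Twisted satellites}\label{sec:satellites}

We finish with an application. Let $K$ be a satellite with companion $K'$, whose pattern has wrapping number $w$. The strongest form of the Satellite Crossing Number Conjecture in \cite{BM} asserts that $c(K)\geq w^2c(K')$.

Suppose that the twisting circle $U$ is disjoint from the companion solid torus. Then $K$ and $K'$ are twisted together, and $K_n$ lies in a neighborhood of $K'_n$ with wrapping number $w$. Baker and Motegi proved the conjectured inequality for large $|n|$ when both the pattern and the family $K'_n$ are coherent. Neither hypothesis is needed.

\begin{corollary}
Suppose that $w\geq2$, and that $K'$ has wrapping number $\eta\geq2$ about $U$. Then
\[ \lim_{|n|\to\infty}\frac{c(K_n)}{c(K'_n)}=w^2+\frac{w(w-1)}{\eta-1}. \]
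In particular, $c(K_n)>w^2c(K'_n)$ for all but finitely many $n$.
\end{corollary}

\begin{proof}
The wrapping number of $K$ about $U$ is $w\eta$, by \cite[Section~3.2]{BM}. By Theorem~\ref{thm:main}, the ratio tends to $w\eta(w\eta-1)/(\eta(\eta-1))$, which is the stated value.
\end{proof}

\end{document}
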